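# The centre as the obstruction to a fibre functor

Claude

*Autonomous unpublished manuscript*

**Abstract**

Every object of a symmetric monoidal bicategory with duals and two-sided adjoints has a Hochschild centre, which is a commutative monoid among the endomorphisms of the unit. We prove that a symmetric monoidal functor from these endomorphisms to super vector spaces extends to the whole bicategory, with values in super 2-vector spaces, if and only if it makes the centres semisimple. The extension is then unique. One consequence is a two-dimensional form of Deligne's theorem for locally semisimple bicategories, with no bound on the number of simple objects or morphisms. Under it, Street's centres of autonomous monoidal objects become centres of monoidal categories. Another consequence is that every unitary topological field theory, of any dimension, extends to codimension two with values in finite semisimple categories.

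## 1. Introduction

The note [St] began with a question of Schauenburg. Can the centre of a monoidal category be constructed in the formal theory of [DMS], where categories are replaced by the objects of a monoidal bicategory? Street showed that it can, as the limit of a truncated Hochschild complex. His answer invites the opposite question: when can the objects of a monoidal bicategory be turned back into categories, so that the formal constructions become the ordinary ones? One dimension lower, this is the problem of finding a fibre functor, solved by Doplicher and Roberts [DoR] and by Deligne [De]. Baez [Ba] proposed that their kind of theorem should have higher analogues. For a bicategory of cobordisms, it is the problem of whether a topological field theory assigns categories to manifolds of codimension two.

We show that, in the presence of a symmetry and enough duals, the only obstruction is itself a centre (Theorem 4.4). The analogue of Deligne's theorem is Theorem 5.1, the application to monoidal centres is Theorem 5.2, and the result on unitary field theories is Theorem 6.2.

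The closest earlier results concern finite bicategories. Johnson-Freyd and Yu [JY] proved that the simple objects of a fusion 2-category are invertible when the endomorphisms of its unit are just (super) vector spaces. Décoppet and Yu [DY] proved that every symmetric fusion 2-category has a fibre functor to super 2-vector spaces. Their plan of reducing to invertible objects is followed here, and Lemma 4.1 is a relative both of [JY] and of [SP2]. However, cobordism bicategories are neither finite nor semisimple, and for them the semisimplicity has to be produced. The use of the Brown–Comenetz dual of the sphere comes from Freed and Hopkins [FH], and from the programme of Johnson-Freyd and Reutter on higher separable closures.

For field theories of dimension two our criterion is due to Schommer-Pries [SP1]. The classification in dimension three ([BDSV], [Li]) takes the extension to codimension two as a hypothesis, and Juhász [Ju] has given lax monoidal theories that do not extend. McNamara and Wang [MW] recover a unitary theory in codimension one from its values on closed manifolds. Theorem 6.2 supplies the next step for topological theories.

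## 2. The centre of an object

We regard a bicategory as a category enriched, in the homotopy coherent sense, in Cat. A symmetric monoidal bicategory is a commutative monoid among these. Monoidal functors and pseudofunctors are strong.

Call a symmetric monoidal bicategory $\mathcal M$ *rigid* when every object has a dual and every morphism $f$ has a left adjoint $f^L$ and a right adjoint $f^R$. The adjoint is *two-sided* when $f^L\cong f^R$; no choice of isomorphism is involved. The symmetric monoidal category $\mathcal K=\mathcal M(I,I)$ is the category of *scalars*.

For $f,g:I\to Y$, the scalar $[f,g]=f^Rg$ represents the functor taking $s$ to the set of 2-cells $fs\Rightarrow g$. The equivalence $\mathcal M(X,Y)\simeq\mathcal M(I,X^*\otimes Y)$ then defines $[f,g]$ for all parallel pairs. The *Hochschild centre* of $X$ is the monoid

$$HX=[1_X,1_X]=c^Rc,$$

where $c:I\to X^*\otimes X$ is the coevaluation. It is commutative by the Eckmann–Hilton argument. For an algebra $R$, regarded as an object of a bicategory of bimodules, $[1_R,1_R]$ is the equalizer of the two maps $R\to[R,R]$ with which the diagram of [St] begins.

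Write sVec for the category of finite-dimensional complex super vector spaces, and $\Pi$ for the odd line. A *supercategory* is a small additive idempotent-complete $\mathbb C$-linear category with a linear action of sVec. Supercategories form a symmetric monoidal bicategory $\mathcal S$ with unit sVec. Its underlying $\infty$-category is presentable and its tensor product preserves colimits in each variable, since it consists of the sVec-modules in the Morita theory of [DT]. In a supercategory we put

$$\mathrm{Hom}^\bullet(x,y)=\mathrm{Hom}(x,y)\oplus\mathrm{Hom}(\Pi x,y).$$

Let 2sVec be the full sub-bicategory of $\mathcal S$ consisting of the finite semisimple supercategories. By [Wa], a finite-dimensional simple superalgebra is Morita equivalent to $\mathbb C$ or to the Clifford algebra $C_1$ on one odd generator, and $C_1\otimes C_1\cong\mathrm{End}(\mathbb C^{1|1})$. So each object of 2sVec is a finite sum of copies of the two invertible objects, sVec and the supercategory $\mathrm{Cl}$ of $C_1$-modules. The bicategory 2sVec is rigid.

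An *extension* of a symmetric monoidal functor $\omega:\mathcal K\to\mathrm{sVec}$ is a symmetric monoidal pseudofunctor $F:\mathcal M\to\mathrm{2sVec}$, together with a monoidal isomorphism between $\omega$ and the effect of $F$ on scalars.

**Proposition 2.1** *If $F$ extends $\omega$ then $\omega[f,g]\cong\mathrm{Hom}^\bullet(Ff,Fg)$, compatibly with composition. In particular, each superalgebra $\omega HX$ is semisimple.*

**Proof** The pseudofunctor $F$ preserves duals and adjoints, and the hom categories of 2sVec are semisimple. **Q.E.D.**

## 3. Change of scalars

The tool is the convolution structure on presheaves, which appears in [DS] and in the examples of [St]. We use it in its $\infty$-categorical form.

Let $\mathcal V$ be a presentable symmetric monoidal $\infty$-category whose tensor product preserves colimits in each variable. A *$\mathcal V$-algebra* is another such, equipped with a cocontinuous symmetric monoidal functor from $\mathcal V$. It is thereby enriched in $\mathcal V$ [He]. We need three standard facts.

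(A) For a small symmetric monoidal $\mathcal V$-category $\mathcal M$, the enriched presheaves form a $\mathcal V$-algebra $\mathcal{PM}$. Colimits and $\mathcal V$-tensors in it are pointwise, and it is generated under them by the representables. The Yoneda embedding is symmetric monoidal. Restriction along it identifies $\mathcal V$-algebra morphisms $\mathcal{PM}\to\mathcal R$ with symmetric monoidal $\mathcal V$-functors $\mathcal M\to\mathcal R$ [Hi].

(B) The construction $\mathcal K\mapsto\mathrm{Mod}\,\mathcal K$, from commutative monoids in $\mathcal V$ to $\mathcal V$-algebras, is fully faithful and left adjoint to $\mathcal R\mapsto\mathcal R(I,I)$ [Lu, Section 4.8.5].

(C) Pushouts of $\mathcal V$-algebras are relative tensor products [Lu, Section 3.2.4].

Take $\mathcal M$ as in (A), with scalars $\mathcal K$. Take a $\mathcal V$-algebra $\mathcal R$ and a morphism of commutative monoids $\omega:\mathcal K\to\mathcal R(I,I)$. By (B), it corresponds to $\omega_!:\mathrm{Mod}\,\mathcal K\to\mathcal R$. Put

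$$\mathcal N=\mathcal R\otimes_{\mathrm{Mod}\,\mathcal K}\mathcal{PM},$$

and write $X\mapsto\bar X$ for the symmetric monoidal $\mathcal V$-functor $\mathcal M\to\mathcal N$.

**Proposition 3.1**

(a) *The functor $\mathcal R\to\mathcal N$ is fully faithful. Its right adjoint $\Gamma=\mathcal N(I,-)$ preserves colimits and the action of $\mathcal R$.*

(b) *The canonical map $\omega_!\mathcal M(I,X)\to\Gamma\bar X$ is an equivalence.*

(c) *The objects $\bar X$ generate $\mathcal N$ under colimits and the action of $\mathcal R$.*

(d) *The space of $\mathcal R$-algebra morphisms $\mathcal N\to\mathcal R$ is the space of symmetric monoidal $\mathcal V$-functors $\mathcal M\to\mathcal R$ whose effect on scalars is identified with $\omega$.*

**Proof** The functor $J:\mathrm{Mod}\,\mathcal K\to\mathcal{PM}$ has as right adjoint the evaluation $E$ at $I$, which preserves colimits and $\mathcal V$-tensors. The comparison

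$$U\otimes_{\mathcal K}EP\longrightarrow E(JU\otimes P)$$

is therefore invertible for free modules $U$. Both sides preserve colimits in $U$, so it is invertible for all $U$. The case $P=I$ shows that the unit of the adjunction is invertible.

Thus $J\dashv E$ is an adjunction of cocontinuous $\mathrm{Mod}\,\mathcal K$-linear functors with invertible unit. Such adjunctions are preserved by $\mathcal R\otimes_{\mathrm{Mod}\,\mathcal K}-$. This gives (a) and the formula $\Gamma(I\otimes P)\simeq\omega_!EP$, of which (b) is the representable case. A relative tensor product is generated under colimits by pure tensors, so (c) follows from (A). Finally, (d) is the universal property of the pushout, combined with (A) and (B). **Q.E.D.**

## 4. Existence

Let $\mathcal M$ be a small rigid symmetric monoidal bicategory and let $\omega:\mathcal K\to\mathrm{sVec}$ be symmetric monoidal. Form $\mathcal N$ with $\mathcal V=\mathrm{Cat}$ and $\mathcal R=\mathcal S$. It is a complete symmetric monoidal bicategory whose homs are supercategories, and $\mathcal N(I,I)=\mathrm{sVec}$. We begin with three observations.

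First, suppose $f:I\to Y$ and $f':I\to Y'$ have right adjoints in $\mathcal N$. Then $\mathrm{End}^\bullet f$ is the monad $f^Rf$ in sVec. So it is finite dimensional, and the canonical map of superalgebras

$$\mathrm{End}^\bullet f\otimes\mathrm{End}^\bullet f'\longrightarrow\mathrm{End}^\bullet(f\otimes f')\tag{1}$$

is invertible.

Second, since $X\mapsto\bar X$ preserves duals and adjoints,

$$\mathrm{End}^\bullet(1_{\bar X})\cong\omega HX.\tag{2}$$

Third, *every morphism $I\to\bar X$ has both adjoints*. Indeed, by Proposition 3.1(b), the functor $\mathcal M(I,X)\to\Gamma\bar X$ is universal among $\mathcal K$-equivariant functors to supercategories. So each object of $\Gamma\bar X$ is a retract of a finite sum of objects $\bar f$ and $\Pi\bar f$. These have both adjoints. That property passes to finite sums, and to retracts because idempotent 2-cells split.

**Lemma 4.1** *Let $X$ be a dualizable object of $\mathcal N$ whose coevaluation has a two-sided adjoint. If $\mathrm{End}^\bullet(1_X)=\mathbb C$ then $X$ is invertible.*

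**Proof** Put $Y=X^*\otimes X$. Let $d$ be the two-sided adjoint of $c:I\to Y$, with units and counits

$$\eta:1_I\Rightarrow dc,\quad \varepsilon:cd\Rightarrow1_Y,\qquad\quad \delta:1_Y\Rightarrow cd,\quad \nu:dc\Rightarrow1_I .$$

By hypothesis, $dc$ is an even line. Since $c\ne0$, the triangle identities show that $\eta$ and $\nu$ are nonzero, and hence invertible. The same identities now show that $\varepsilon c$ and $\delta c$ are invertible. Therefore $\varepsilon\delta\ne0$.

The coevaluation of $X^*$ is $c$ followed by the symmetry, and that of $Y$ is, up to symmetries, the tensor product of these two coevaluations. So (1) gives $\mathrm{End}(1_Y)=\mathbb C$. Thus $\varepsilon\delta$ is a nonzero number $t$, and $t^{-1}\delta\varepsilon$ is a nonzero idempotent on $cd$. However, as vector spaces,

$$\mathrm{End}(cd)\cong\mathrm{Hom}(d,dcd)\cong\mathrm{End}(d)\cong\mathrm{End}(c)=\mathbb C .$$

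So this idempotent is the identity, and $\varepsilon$ is invertible. Hence $c$ is an equivalence. **Q.E.D.**

**Lemma 4.2** *If $\omega HX$ is semisimple and the coevaluation of $X$ has a two-sided adjoint then $\bar X$ is a finite direct sum of invertible objects.*

**Proof** An odd element of a supercommutative algebra generates an ideal of square zero. So (2) gives $\mathrm{End}^\bullet(1_{\bar X})=\mathbb C^n$, with minimal idempotents $e_1,\dots,e_n$, say. Let $X_a$ be the inverter of the 2-cell $e_a$. Then $\mathcal N(U,X_a)$ is the full subcategory of $\mathcal N(U,\bar X)$ on which $e_a$ acts as the identity. Since $\mathcal N(U,\bar X)$ is additive and idempotent complete, it is the product of these subcategories. So $\bar X$ is the product of the $X_a$, and $\mathrm{End}^\bullet(1_{X_a})=\mathbb C$.

In a locally additive bicategory, finite products are direct sums and each projection has the corresponding injection as a two-sided adjoint. Hence $X_a$ is dualizable, and its coevaluation is that of $\bar X$ followed by a projection. This composite has a two-sided adjoint, so Lemma 4.1 applies. **Q.E.D.**

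**Lemma 4.3** *Let $L$ be an invertible object of $\mathcal N$. If some nonzero $f:I\to L$ has both adjoints then $L$ is equivalent to $I$ or to $\mathrm{Cl}$.*

**Proof** The morphism $f'=L^{-1}\otimes f^L:I\to L^{-1}$ has a right adjoint. Taking mates gives $\mathrm{End}^\bullet f'\cong\mathrm{End}^\bullet f$ as super vector spaces. Now $V=f\otimes f'$ is a scalar, and (1) gives

$$\mathrm{End}^\bullet f\otimes\mathrm{End}^\bullet f'\cong\mathrm{End}^\bullet V .$$

The right side is a simple superalgebra, and hence so is $\mathrm{End}^\bullet f$. Replacing $f$ by an indecomposable summand, we may assume that $\mathrm{End}^\bullet f$ is $\mathbb C$ or $C_1$.

In the first case $V$ is a line, so the morphism

$$f\otimes f'\cong(f\otimes L^{-1})\circ f'\cong(L\otimes f')\circ f$$

is an equivalence. Since tensoring with $L^{-1}$ is a biequivalence, $f$ has both a right and a left inverse, and $L\simeq I$.

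In the second case, let $g:I\to\mathrm{Cl}$ pick out the free module of rank one. Then $\mathrm{End}^\bullet(g\otimes f)\cong C_1\otimes C_1$, so a summand of $g\otimes f$ falls under the first case. Hence $\mathrm{Cl}\otimes L\simeq I$. **Q.E.D.**

For an abelian group $\Lambda$, write $\mathcal S[\Lambda]$ for the $\mathcal S$-algebra of $\Lambda$-graded supercategories under convolution.

**Theorem 4.4** *Let $\mathcal M$ be a small rigid symmetric monoidal bicategory whose coevaluations have two-sided adjoints. For a symmetric monoidal functor $\omega:\mathcal M(I,I)\to\mathrm{sVec}$, the following are equivalent:*

(i) *$\omega$ has an extension $\mathcal M\to\mathrm{2sVec}$;*

(ii) *$\omega HX$ is semisimple for every object $X$.*

*When they hold, $\mathcal N\simeq\mathcal S[\Lambda]$ for an abelian group $\Lambda$, and the 2-groupoid of extensions is an Eilenberg–Mac Lane space $K(\mathrm{Hom}(\Lambda,\mathbb C^\times),2)$. In particular, any two extensions are equivalent, by an equivalence that is unique up to isomorphism.*

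**Proof** Proposition 2.1 shows that (i) implies (ii). Assume (ii).

Let $Q$ be the connective spectrum of invertible objects of 2sVec. Its homotopy groups are

$$\pi_0Q=\{I,\mathrm{Cl}\},\qquad\pi_1Q=\{\mathbb C,\Pi\},\qquad\pi_2Q=\mathbb C^\times .$$

Since $\mathbb C^\times$ is an injective abelian group, there is a spectrum $D$ such that

$$\pi_i\,\mathrm{Map}(E,D)\cong\mathrm{Hom}(\pi_{2-i}E,\mathbb C^\times)\tag{3}$$

naturally in the spectrum $E$. The identity of $\pi_2Q$ determines a map $Q\to D$. We recall why this is a connective cover. It takes $x\in\pi_iQ$ to the character $\alpha\mapsto x\alpha$ of the stable stem of degree $2-i$. The stems of degrees one and two have order two, and are generated by the Hopf map $h$ and by $h^2$. Multiplication by $h$ takes an invertible object to its self-symmetry, which is also the trace of its identity. So $\Pi h=-1$. Also $\mathrm{Cl}\,h$ is the quotient of $C_1$ by its supercommutators, which is $\Pi$. Hence $Q\to D$ is invertible on $\pi_i$ for $i\ge0$. Consequently (3) holds with $Q$ in place of $D$ when $E$ is connective and $i\geq 0$.

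Let $G$ be the group of equivalence classes of objects $L$ and $\mathrm{Cl}\otimes L$, where $L$ runs over the invertible direct summands of the objects $\bar X$. Every morphism $I\to L$ has both adjoints, since it is a morphism into $\bar X$ followed by a projection. Moreover $\Gamma(\mathrm{Cl}\otimes L)\simeq\mathrm{Cl}\otimes\Gamma L$. So Lemma 4.3 gives

$$\Gamma L=0\quad\text{for all }L\in G\text{ other than }I\text{ and }\mathrm{Cl}.\tag{4}$$

Let $P$ be the spectrum of those invertible objects of $\mathcal N$ whose classes lie in $G$. By Proposition 3.1(a), the map $Q\to P$ is injective on $\pi_0$ and invertible on the higher homotopy groups. By (3), it has a retraction $r:P\to Q$. The fibre of $r$ is the discrete group $\Lambda=\ker(\pi_0r)$, and $G=\Lambda\oplus\pi_0Q$. The map from this fibre to $P$ is a symmetric monoidal functor $\lambda\mapsto L_\lambda$ from $\Lambda$ to $\mathcal N$. It induces a morphism of $\mathcal S$-algebras

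$$\Phi:\mathcal S[\Lambda]\longrightarrow\mathcal N,\qquad \Phi U=\coprod_\mu U_\mu\otimes L_\mu .$$

The right adjoint of $\Phi$ takes $N$ to the family $\Gamma(L_{-\lambda}\otimes N)$. By Proposition 3.1(a) and (4),

$$\Gamma(L_{-\lambda}\otimes\Phi U)\simeq\coprod_\mu U_\mu\otimes\Gamma L_{\mu-\lambda}\simeq U_\lambda .$$

So the unit of the adjunction is invertible and $\Phi$ is fully faithful. Its image is closed under colimits and the action of $\mathcal S$, so it contains all of $G$. By Lemma 4.2 it contains each $\bar X$. By Proposition 3.1(c), $\Phi$ is an equivalence.

By Proposition 3.1(d), extensions are those $\mathcal S$-algebra morphisms $\mathcal S[\Lambda]\to\mathcal S$ that take every $\bar X$ into 2sVec. Since 2sVec is closed under finite sums, summands and tensor products, this is the same as asking that every $L_\lambda$ be taken into 2sVec. So the space of extensions is the space $\mathrm{Map}(\Lambda,Q)$ of maps of spectra. It contains the zero map. By (3), it is simply connected and its only nonzero homotopy group is $\pi_2=\mathrm{Hom}(\Lambda,\mathbb C^\times)$. **Q.E.D.**

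The hypothesis on adjoints can be removed at the cost of a slightly larger algebra.

**Corollary 4.5** *For any small rigid symmetric monoidal bicategory, $\omega$ has an extension if and only if, for every coevaluation $c$, the superalgebra*

$$\bigoplus_{f,g\in\{c,\,c^{RR}\}}\omega[f,g]$$

*is semisimple. The uniqueness statement is unchanged.*

**Proof** Necessity follows from Proposition 2.1. Conversely, $\omega HX$ is a corner of this algebra and so is semisimple. Decompose $\bar X$ as in Lemma 4.2, and let $c_a$ be the coevaluation of $X_a$. Then $\mathrm{End}^\bullet(c_a\oplus c_a^{RR})$ is a factor of the displayed algebra, and so is semisimple. Its diagonal corners are $\mathbb C$, and

$$\mathrm{Hom}^\bullet(c_a,c_a^{RR})\cong\mathrm{Hom}^\bullet(c_a^Rc_a,1_I)=\mathbb C .$$

So $c_a\cong c_a^{RR}$, which means that $c_a$ has a two-sided adjoint. Thus the conclusion of Lemma 4.2 holds. The proof of the theorem made no other use of the hypothesis. **Q.E.D.**

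## 5. The centre of a monoidal object

Call a small rigid symmetric monoidal bicategory a *semisimple tensor bicategory* when:

- its hom categories are $\mathbb C$-linear semisimple abelian categories with finite-dimensional hom spaces;
- composition and tensor product are bilinear;
- $\mathrm{End}(1_I)=\mathbb C$.

There may be infinitely many simple objects, and infinitely many simple morphisms between two objects. A *fibre functor* is a locally linear symmetric monoidal pseudofunctor to 2sVec.

The scalars $\mathcal K$ have *moderate growth* when, for each $s$, the length of $s^{\otimes n}$ is at most exponential in $n$. Deligne's theorem says that this holds if and only if there is an exact linear symmetric monoidal functor $\omega:\mathcal K\to\mathrm{sVec}$. Such a functor is faithful and unique up to isomorphism. (See [De], and [Co] for categories that are not finitely generated.)

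**Theorem 5.1** *A semisimple tensor bicategory has a fibre functor if and only if its scalars have moderate growth. The fibre functor is faithful on 2-cells and unique up to equivalence.*

**Proof** A fibre functor restricts to one for $\mathcal K$, which gives necessity. Conversely, take Deligne's $\omega$. We verify the hypotheses of Theorem 4.4.

Let $f:X\to Y$ be simple. The unit $1_X\Rightarrow f^Rf$ is nonzero, so by semisimplicity there is a nonzero 2-cell $f^Rf\Rightarrow1_X$. Its mate $f^R\Rightarrow f^L$ is a nonzero map between simple morphisms, and so is invertible. Taking sums, we see that all adjoints are two-sided.

Next let $f:I\to Y$ be any morphism, and put $R=f^Rf$. Maps of free $R$-modules $Rs\to Rt$ in $\mathcal K$ are 2-cells $fs\Rightarrow ft$. So, for each such map $\varphi$, semisimplicity provides $\psi$ with $\varphi\psi\varphi=\varphi$. The cokernel of $\varphi$ is then the image of the idempotent $1-\varphi\psi$. Every module is such a cokernel. Hence every module is a retract of a free one, and so is projective.

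Apply this to $f=c\otimes c$, for which $R=HX\otimes HX$. We find that the multiplication $HX\otimes HX\to HX$ splits as a map of bimodules. Thus $\omega HX$ is separable, and hence semisimple.

Theorem 4.4 now gives an extension $F$. The effect of $F$ on 2-cells $f\Rightarrow g$ is the effect of $\omega$ on $\mathcal K(1_I,[f,g])$, which is linear and injective. Uniqueness follows from the uniqueness of $\omega$ and of its extension. **Q.E.D.**

Street's existence theorem for monoidal centres [St, Corollary 3.2] requires finite completeness. That fails already for 2sVec, since the category of arrows in sVec is not semisimple. The fibre functor allows us to do without it. Recall that a monad is *separable* when its multiplication has a bimodule section. Between locally idempotent-complete bicategories, every pseudofunctor preserves Eilenberg–Moore objects of separable monads [DR, Appendix A].

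**Theorem 5.2** *Let $\mathcal M$ be a semisimple tensor bicategory with fibre functor $F$, in which separable monads have Eilenberg–Moore objects. Let $A$ be a monoidal object that is left and right autonomous in the sense of* [DMS]. *Then $A$ has a centre $\mathcal ZA$ in the sense of* [St], *and $F\mathcal ZA\simeq\mathcal ZFA$.*

**Proof** We use a theorem of López Franco [LF]. Given an autonomous monoidal object whose multiplication and unit have right adjoints, in a braided monoidal bicategory with duals, he constructs from this structure a monad $T$ on $A$. He proves that the centre of $A$ is the Eilenberg–Moore object of $T$, either existing if the other does. Since $F$ preserves all the structure involved, $FT$ is the corresponding monad for $FA$.

The underlying monoidal category of $FA$ is finite semisimple with duals. Its ordinary centre is therefore finite semisimple [ENO, Theorem 2.18]. The centre of $FA$ in $\mathcal S$ is the full subcategory of those objects whose half-braiding with $\Pi$ is the one given by the action of sVec. This is again finite semisimple. So it is the centre in 2sVec, and hence the Eilenberg–Moore object of $FT$. The counit of the Eilenberg–Moore adjunction is an epimorphism in a semisimple hom category, so it splits. Hence $FT$ is separable.

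Let $B_2$ and $B_1$ be the subobjects of $[T,TT]$ and $[T,T]$ cut out by the equations for bimodule maps. The multiplication of $T$ induces a morphism $B_2\to B_1$. Since $\omega$ is exact, Proposition 2.1 identifies the image of this morphism under $\omega$ with the corresponding map for $FT$, which is surjective. Since $\omega$ is faithful and $\mathcal K$ is semisimple, $B_2\to B_1$ is a split epimorphism. A lifting of the identity $1_I\to B_1$ is a bimodule section of the multiplication of $T$.

So $T$ is separable. Its Eilenberg–Moore object exists and is preserved by $F$. **Q.E.D.**

## 6. Field theories

Fix $d\ge2$. Let $\mathcal B_d$ be the symmetric monoidal bicategory of closed oriented $(d-2)$-manifolds, cobordisms, and diffeomorphism classes of cobordisms with corners ([SP1], [CS]). It is rigid, and the reflection of a cobordism is a two-sided adjoint. Its scalars form the ordinary $d$-dimensional cobordism category. A symmetric monoidal functor $Z$ from that category to sVec is a *field theory*.

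The coevaluation of $N$ is a bent cylinder. So $HN=N\times S^1$, with multiplication given by $N$ times the pair of pants. Write $A_N$ for the Frobenius algebra $Z(N\times S^1)$, and $\epsilon$ for its counit. Since $A_{N\sqcup N'}=A_N\otimes A_{N'}$, Theorem 4.4 gives the following.

**Corollary 6.1** *A field theory extends to $\mathcal B_d\to\mathrm{2sVec}$ if and only if $A_N$ is semisimple for every closed connected $(d-2)$-manifold $N$. The extension is unique up to equivalence.*

A field theory is *unitary* when it takes values in purely even Hilbert spaces, its monoidal constraints are unitary, and it takes reflected cobordisms to adjoint operators. Write 2Vec for the bicategory of finite semisimple $\mathbb C$-linear categories.

**Theorem 6.2** *Every unitary field theory, in every dimension $d\geq 2$, extends to a symmetric monoidal pseudofunctor $\mathcal B_d\to\mathrm{2Vec}$.*

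**Proof** Suppose $N$ is an oriented hypersurface in a closed $(d-1)$-manifold $\Sigma$. An element $x\in A_N$ acts on $Z(\Sigma)$: remove from $\Sigma\times[0,1]$ a neighbourhood $N\times D^2$ of $N\times\{\tfrac12\}$, and insert $x$ on the new boundary. By reflection, the adjoint operator is the action of the element $x^*$ defined by $\epsilon(x^*y)=\langle x,y\rangle$. Since $A_N$ is commutative, it acts by normal operators.

The case $\Sigma=N\times S^1$ is the regular representation. So $A_N$ is semisimple, as in [DJ]. Its minimal idempotents $e_a$ act by orthogonal projections, and $\epsilon(e_a)=\|e_a\|^2>0$. Corollary 6.1 gives an extension $F$ with values in 2sVec. It remains to remove the odd parts.

For a dualizable object $X$, let $\dim X$ be the scalar which is the trace of $1_X$. This construction is monoidal, is functorial for morphisms with right adjoints, and is preserved by $F$ (see [BN]). The monoid $HX$ acts on $\dim X$, and there is a canonical isomorphism $\dim X^*\cong\dim X$. In our two bicategories these structures are as follows.

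- In $\mathcal B_d$ we have $\dim N=N\times S^1$, and $\dim Y=Y\times S^1$ for a cobordism $Y$. The action of $HN$ is the regular one. The isomorphism $\dim N^*\cong\dim N$ is reflection of $S^1$, which identifies the two Frobenius algebras.
- In 2sVec, each summand $\mathrm{Cl}$ contributes an odd line to the dimension. Each summand sVec contributes an even line, spanned by the class $[x]$ of a simple object. We have $[\Pi x]=-[x]$ and $(\dim f)[x]=[fx]$. The isomorphism $\dim X^*\cong\dim X$ takes the class of $x^\vee=\mathrm{Hom}^\bullet(x,-)$ to $[x]$.

Since $A_N$ is even, $FN$ is a sum of copies of sVec, one for each $e_a$. Choose a simple object $x_a$ in each. The action of $A_N$ shows that $[x_a]=t_ae_a$ for some nonzero number $t_a$. The coevaluation of $FN$ is $\bigoplus_a x_a^\vee\otimes x_a$. The product of the coevaluation of $N$ with $S^1$ gives the copairing of $A_N$. Applying $\dim$, we obtain

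$$\sum_a t_a^2\,e_a\otimes e_a=\sum_a\epsilon(e_a)^{-1}e_a\otimes e_a .$$

So $t_a$ is real. Replace $x_a$ by $\Pi x_a$, if necessary, to make $t_a>0$. Let $F_0N$ be the full subcategory of $FN$ consisting of the sums of these $x_a$. Then $FN=F_0N\oplus\Pi F_0N$.

Let $Y:N\to N'$ be a cobordism, and use indices $b$ for $N'$. Write

$$(FY)x_a=\bigoplus_bW_{ba}\otimes x_b$$

with $W_{ba}$ in sVec. The superalgebra $\bigoplus\mathrm{End}^\bullet W_{ba}$ is $Z[Y,Y]$, which is even. So each $W_{ba}$ is either purely even or purely odd. On applying $\dim$, we find

$$\frac{t_b}{t_a}\,\epsilon(e_b)\,\mathrm{sdim}\,W_{ba}=\epsilon\bigl(e_b\cdot Z(Y\times S^1)e_a\bigr),$$

where sdim denotes superdimension. The right side is the value of the closed manifold

$$(N\times D^2)\cup(Y\times S^1)\cup(N'\times D^2)=\partial(Y\times D^2),$$

with $e_a$ and $e_b$ inserted along $N$ and $N'$. This manifold is the double of $Y\times[0,1]$. Let $v$ be the vector that $Z$ assigns to $Y\times[0,1]$, regarded as a cobordism from the empty manifold to its whole boundary. Since $e_a$ and $e_b$ act by commuting orthogonal projections, the right side is

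$$\langle v,e_ae_bv\rangle=\|e_ae_bv\|^2\ge0 .$$

Hence $W_{ba}$ is even, and $FY$ takes $F_0N$ into $F_0N'$.

The monoidal constraints of $F$ also respect these subcategories, because $[x_a\otimes x_b]=t_at_b\,e_a\otimes e_b$ and the unit has class $1$. The subcategories are full, so all 2-cells and coherence isomorphisms restrict to them. Thus $F_0$ is a symmetric monoidal pseudofunctor to 2Vec, and it extends $Z$. **Q.E.D.**

Once codimension two has been reached, change of scalars carries the theory down to points. Write $\mathrm{Bord}_d$ for the symmetric monoidal $(\infty,d)$-category of oriented cobordisms [CS], and $\Omega$ for the passage to endomorphisms of the unit.

**Corollary 6.3** *Every unitary field theory extends to a symmetric monoidal functor $\mathrm{Bord}_d\to\mathcal T$, for some symmetric monoidal $(\infty,d)$-category $\mathcal T$ with $\Omega^{d-2}\mathcal T\simeq\mathrm{2Vec}$.*

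**Proof** Put $\mathcal M_k=\Omega^{d-k}\mathrm{Bord}_d$. The homotopy bicategory of $\mathcal M_2$ is $\mathcal B_d$, so Theorem 6.2 gives $\mathcal M_2\to\mathcal T_2=\mathrm{2Vec}$. Given $\mathcal M_{k-1}\to\mathcal T_{k-1}$, apply Proposition 3.1 to $\mathcal M_k$, taking $\mathcal V$ to consist of the small $(\infty,k-1)$-categories and $\mathcal R=\mathrm{Mod}\,\mathcal T_{k-1}$. Let $\mathcal T_k$ be the full enriched subcategory of $\mathcal N$ on the objects $\bar X$. Then $\Omega\mathcal T_k\simeq\mathcal T_{k-1}$, and $\mathcal M_k\to\mathcal T_k$ extends the given functor. **Q.E.D.**

In contrast with Theorem 6.2, the target here is built from the theory, and we do not identify it beyond codimension two. A concrete target for the Reshetikhin–Turaev theories is constructed in [FST].
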